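\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
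\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fF}{\mathfrak{F}}

\title{Mazur's conjecture for a majority of elliptic curves\\ over any number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 1972, Mazur conjectured that the Selmer group of an ordinary elliptic curve over the cyclotomic $\Z_p$-extension of a number field $F$ is cotorsion. We prove that for $p=5$ and every $F$, the conjecture holds, with $\mu$-invariant zero, for at least three quarters of the ordinary elliptic curves over $F$ ordered by height. We obtain the same proportion among all elliptic curves for Schneider's extension of the conjecture to arbitrary reduction. We also prove Conjecture A of Coates--Sujatha at $5$ for a proportion at least $1-\frac14 5^{-[F:\Q]}$ of all elliptic curves over $F$.

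To do so, we lift Selmer classes to a Heisenberg group and count the lifts as orbits of special linear groups on genus one models. A counterexample produces lifts satisfying a reciprocity law which holds for only one fifth of the local mass. The argument uses neither modularity nor any assumption on the rank.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1972, Mazur \cite{Mazur} began the study of elliptic curves in towers of number fields. Let $E$ be an elliptic curve over a number field $F$ with good ordinary reduction above $p$, and let $F_\infty$ be the cyclotomic $\Z_p$-extension of $F$. Mazur conjectured that $\Sel_{p^\infty}(E/F_\infty)$ is cotorsion over the Iwasawa algebra. This would imply that $E(F_\infty)$ is finitely generated. The conjecture is open, and its two classical cases are the following.

\begin{thm}[Mazur \cite{Mazur}; Kato \cite{Kato}, Rohrlich \cite{Rohrlich}]\label{known}
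Mazur's conjecture holds if $\Sel_{p^\infty}(E/F)$ is finite. It also holds if $E$ comes from a curve over $\Q$ with good ordinary reduction at $p$ and $F/\Q$ is abelian.
\end{thm}

The first case excludes all curves of positive rank, which are expected to make up half of all curves. The second depends on modularity and on an Euler system, and neither is available over a general number field. As a consequence of our main theorem, the conjecture holds at $5$ for a majority of curves over every number field.

\begin{thm}\label{ordinary}
Let $F$ be any number field and let $p=5$. Order by height the elliptic curves over $F$ with good ordinary reduction above $5$. For at least $75\%$ of them, $\Sel_{5^\infty}(E/F_\infty)$ is cotorsion with $\mu$-invariant zero, and $E(F_\infty)$ is finitely generated.
\end{thm}

Coates and Sujatha \cite[Conjecture A]{CS} conjectured that the dual of the fine Selmer group over $F_\infty$ is always finitely generated over $\Z_p$. This is the analogue for elliptic curves of Iwasawa's $\mu=0$ conjecture. Here our proportion tends to $1$ with the degree of $F$.

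\begin{thm}\label{fine}
Let $F$ be a number field of degree $d$. Conjecture A holds at $p=5$ for a proportion at least $1-\frac{1}{4\cdot 5^{d}}$ of all elliptic curves over $F$ ordered by height. This is $95\%$ over $\Q$, and at least $99\%$ over every other number field.
\end{thm}

\subsection{Iwasawa invariants in families}

Over $\Q$, Greenberg \cite[Conjecture 1.11]{Greenberg} predicts that $\mu=0$ whenever $E[p]$ is irreducible. The recent preprint \cite{GreenbergLargeP} proves this, together with Conjecture A, for each fixed $E/\Q$ at all but finitely many primes. We are concerned with the other regime, in which the prime is fixed and the curve varies.

This regime was studied by Kundu--Ray \cite{KunduRay} and, for fine Selmer groups, by Ray--Sujatha \cite{RaySujatha}. M\"uller--Ray \cite{MullerRay} gave a heuristic model for the vanishing of $\mu$. The closest result to ours is due to Ray. It uses the average size of the $5$-Selmer group, computed by Bhargava--Shankar \cite{BS5}.

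\begin{thm}[Ray \cite{Ray}]
A positive proportion of elliptic curves over $\Q$ have good ordinary reduction at $5$ and $5$-primary Iwasawa invariants $\mu=\lambda=0$.
\end{thm}

These curves all have rank zero. An argument that starts from a finite Selmer group over the base field should never reach more than half of all curves. In positive rank, the classical criterion for cotorsion involves the non-degeneracy of the $p$-adic height pairing \cite{Schneider}, about which the average size of a Selmer group says nothing. We show that the orbit counts behind those averages control a mod $p$ version of the height.

\subsection{Preliminary definitions}

Throughout, $F$ is a number field of degree $d$ and signature $(r_1,r_2)$ with ring of integers $\cO$, and $p\in\{3,5\}$. For a finite prime $v$ we put $d_v=[F_v:\Q_p]$ if $v\mid p$, and $d_v=0$ otherwise.

For $b=(A,B)$ with $\Delta(b)=4A^3+27B^2\neq0$, let $E_b$ be the curve $y^2=x^3+Ax+B$. Following \cite{BSW}, we define its \emph{height} to be
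$$H(E_b)=N(I)\prod_{v\mid\infty}\max\big(|A|_v^{1/4},|B|_v^{1/6}\big),\qquad I=\{a\in F: a^4A\in\cO,\ a^6B\in\cO\},$$
where the absolute values are normalised to satisfy the product formula.

\begin{defn}
For finitely many finite primes $v$, choose a non-empty open and closed subset $\mathcal{C}_v$ of $\{b\in F_v^2:\Delta(b)\ne0\}$ which is stable under $(A,B)\mapsto(a^4A,a^6B)$ for $a\in F_v^\times$. The isomorphism classes of the curves $E_b$ with $b\in\mathcal{C}_v$ for these $v$ form a \emph{congruence family}.
\end{defn}

The family of all curves is a congruence family, and so is the family of curves with good ordinary reduction above $p$. Densities are taken within the family, ordered by height, and ``at least'' refers to lower density.

Let $\Lambda=\Z_p[[\Gal(F_\infty/F)]]$ and let $\fX(E/F)$ be the Pontryagin dual of $\Sel_{p^\infty}(E/F_\infty)$. Let $\fY(E/F)$ be the dual of the fine Selmer group, which consists of the everywhere locally trivial classes in $H^1(F_\infty,E[p^\infty])$. Both are finitely generated $\Lambda$-modules. Put
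$$s(E/F)=\sum d_v,$$
the sum being over the primes $v\mid p$ of potentially supersingular reduction. Since $p\in\{3,5\}$, these are the $v\mid p$ with $v(j(E))>0$. Schneider proved that
\begin{equation}\label{lower}
\rank_\Lambda\fX(E/F)\ge s(E/F),
\end{equation}
and conjectured equality; see \cite[Theorem 1.7 and Conjecture 1.8]{Greenberg}. This contains Mazur's conjecture.

\begin{defn}
We say that $E/F$ satisfies $(\mathrm{M}_p)$ if $\fX(E/F)$ has $\Lambda$-rank $s(E/F)$ and its torsion submodule has $\mu$-invariant zero. We say that $E/F$ satisfies $(\mathrm{A}_p)$ if $\fY(E/F)$ is finitely generated over $\Z_p$.
\end{defn}

\subsection{Outline of the results}

\begin{thm}[Main theorem]\label{main}
Let $F$ be a number field of degree $d$, let $p\in\{3,5\}$, and let $\fF$ be a congruence family of elliptic curves over $F$.
\begin{enumerate}[(a)]
\item Suppose that $s(E/F)\ge s$ for all $E\in\fF$. Outside a subset of $\fF$ of upper density at most
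$$\frac{1}{(p-1)p^{s}},$$
the curve $E$ satisfies $(\mathrm{M}_p)$ over $F$ and over every finite Galois $p$-extension of $F$.
\item Outside a subset of $\fF$ of upper density at most
$$\frac{1}{(p-1)p^{d}},$$
the curve $E$ satisfies $(\mathrm{A}_p)$ over $F$ and over every finite Galois $p$-extension of $F$.
\end{enumerate}
\end{thm}

The prime $p$ may ramify in $F$, may be anomalous, and may divide Tamagawa numbers. Besides Theorems \ref{ordinary} and \ref{fine}, we record two special cases. The first imposes no condition on the reduction.

\begin{cor}\label{allcurves}
Over every number field, at least $75\%$ of all elliptic curves satisfy Schneider's conjecture $\rank_\Lambda\fX(E/F)=s(E/F)$ at $p=5$, and at least $50\%$ satisfy it at $p=3$.
\end{cor}

The second concerns $\Q$, where cotorsion is known and the content lies in the $\mu$-invariant.

\begin{cor}\label{overQ}
Greenberg's $\mu=0$ conjecture holds at $5$ for at least $75\%$ of the elliptic curves over $\Q$ with good ordinary reduction at $5$.
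\end{cor}

\begin{rem}
The results are unconditional, but we do not obtain density one. The argument tests a class only to first order in the cyclotomic variable, and we expect a positive proportion of curves to carry a class which passes that test.
\end{rem}

\subsection{Strategy}

Suppose that $E$ is ordinary and violates $(\mathrm{M}_p)$. Then there is a non-zero class $x\in H^1(F,E[p])$, subject to self-dual local conditions, which deforms along the cyclotomic tower modulo $p$. Local conditions of this kind allow $p$ non-zero classes per curve on average, whereas a counterexample supplies only the $p-1$ multiples of $x$. So counting these classes gives no information.

To gain the missing factor, we change the group. Selmer elements are usually counted as orbits of a quotient $G/\mu_p$, where $G=\SL_3$ or $\SL_5\times\SL_5$. We count the orbits of $G$ itself. The stabiliser is then a Heisenberg group, and an orbit is a class $x$ together with a lift $\xi$ to this group. We attach to $\xi$ local invariants $\lambda_v(\xi)\in\F_p$, whose sum vanishes when $x$ deforms. On genus one models, the vanishing of this sum becomes a congruence condition, and it holds for exactly $1/p$ of the local mass.

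Several of the ingredients are known. The sum of the $\lambda_v$ is a mod $p$ analogue of the height of Mazur--Tate and Schneider \cite{MazurTate,Schneider}, and its vanishing reflects the fact that universal norms have height zero (compare \cite{Howard,Nekovar}). The cochain defining $\lambda_v$ is a Massey product of the kind used by Kim \cite{Kim} for the unipotent fundamental group of a punctured elliptic curve. Massey products are applied to fine Selmer groups in \cite{RaySujathaMassey}, and Heisenberg groups to Selmer groups in \cite{PoonenRains}. We propagate local conditions in the manner of Mazur--Rubin \cite{MazurRubin}. The geometry of numbers is that of Bhargava--Shankar \cite{BS3,BS5} and Bhargava--Shankar--Wang \cite{BSW}, and we quote it as Theorem \ref{count}.

\subsection{Organisation of the paper}

Section \ref{sec:param} describes the orbits of $G$ and their integral models. In Section \ref{sec:iwasawa} we show that a counterexample gives a deformable class, and in Section \ref{sec:reciprocity} we prove the reciprocity law for its lifts. Section \ref{sec:count} bounds the number of lifts with prescribed local behaviour. We compute the local mass in Section \ref{sec:mass} and prove the main theorem in Section \ref{sec:stats}.

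\section{The parametrisations}\label{sec:param}

\subsection{Genus one models}

For $p=3$, let $G=\SL_3$ act on the space $V$ of ternary cubic forms, and put
$$w(b)=t_1t_3^2-t_2^3-At_1^2t_2-Bt_1^3.$$
For $p=5$, let $V$ be the space of $5\times5$ alternating matrices of linear forms in $t_1,\dots,t_5$. An element $(g_1,g_2)$ of $G=\SL_5\times\SL_5$ acts by $\Phi\mapsto g_1\Phi g_1^t$ and by the change of variables $g_2$. The curve attached to $\Phi$ is cut out by the row vector $\Pf(\Phi)$ of signed $4\times4$ Pfaffians. Let $w(b)$ be the alternating matrix with upper triangle
$$\begin{pmatrix}
0&-Bt_1-At_2&t_5&t_4&t_3\\
&0&t_4&t_3&t_2\\
&&0&-t_2&0\\
&&&0&t_1\\
&&&&0
\end{pmatrix}.$$
Up to sign, its Pfaffians are
\begin{equation}\label{pfaffians}
\begin{gathered}
t_1t_4-t_2^2,\qquad t_1t_5-t_2t_3,\qquad t_3^2-t_2t_4-At_1t_2-Bt_1^2,\\
t_3t_4-t_2t_5,\qquad t_4^2-t_3t_5+At_2^2+Bt_1t_2.
\end{gathered}
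\end{equation}
In both cases the curve of $w(b)$ is $E_b$, embedded by $(1:x:y)$ or $(1:x:y:x^2:xy)$. The kernel of the action of $G$ on $V$ is a central subgroup $\mu_p$. For $p=5$ we identify it with the centre of the second factor.

\begin{thm}[\cite{Fisher,BhargavaHo,BS3,BS5}]\label{ait}
There is a $G$-invariant map $\pi\colon V\to\A^2$ over $\Q$ with $\pi(w(b))=b$. Its components have degrees $4,6$ if $p=3$, and $20,30$ if $p=5$. Let $k$ be a field of characteristic zero and let $b\in k^2$ satisfy $\Delta(b)\ne0$. Then $G(\bar k)$ acts transitively on $\pi^{-1}(b)(\bar k)$, and the stabiliser $\Theta_b$ of $w(b)$ is a central extension
$$1\to\mu_p\to\Theta_b\to E_b[p]\to0,$$
acting on $E_b$ by translations.
\end{thm}

Since $H^1(k,G)=1$, the $G(k)$-orbits on $\pi^{-1}(b)(k)$ are in bijection with $H^1(k,\Theta_b)$. The orbit of $g\cdot w(b)$ corresponds to the cocycle $\sigma\mapsto g^{-1}\sigma(g)$. We write $\Aut(\xi)$ for the stabiliser in $G(k)$ of a point in the orbit attached to $\xi$. It is the group of $k$-points of the twist of $\Theta_b$ by $\xi$. The image of $\xi$ in $H^1(k,E_b[p])$ is the class of the associated $p$-covering.

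\subsection{The Heisenberg group}

We write $M=E_b[p]$ and $\Theta=\Theta_b$, and we write $\mu_p$ additively.

\begin{lem}\label{heis}
There is a Galois-equivariant identification $\Theta(\bar k)=\mu_p\times M$ under which
$$(a,m)(a',m')=(a+a'+\beta(m,m'),\,m+m'),$$
where $\beta$ is a non-zero multiple of the Weil pairing.
\end{lem}

\begin{proof}
The action on the variables $t_i$ identifies $\Theta$ with the group of matrices in $\SL_p$ which induce on $E_b$ a translation by a point of $M$. Its commutator pairing is the Weil pairing up to sign \cite[\S23]{Mumford}. Let $\beta$ be one half of the commutator pairing.

The automorphism $[-1]$ of $E_b$ is given by a matrix in $\GL_p(k)$. Conjugation by it is an involution $\theta\mapsto\theta^*$ of $\Theta$ which acts trivially on $\mu_p$ and by $-1$ on $M$. As $p$ is odd, each $m\in M$ has a unique lift $\ell(m)$ with $\ell(m)^*=\ell(m)^{-1}$. The section $\ell$ is Galois-equivariant. If $\ell(m)\ell(m')=\zeta\,\ell(m+m')$, then applying $*$ and inverting gives $\ell(m')\ell(m)=\zeta^{-1}\ell(m+m')$. Hence $\zeta^2$ is the commutator, as required.
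\end{proof}

Cup products of $M$-valued cochains will be taken with respect to $\beta$. A cochain $(\varepsilon,x)$ with values in $\Theta$ is a cocycle exactly when
\begin{equation}\label{cocycle}
dx=0,\qquad d\varepsilon=-x\cup x.
\end{equation}
Thus a class $x\in H^1(k,M)$ lifts to $H^1(k,\Theta)$ if and only if $x\cup x=0$. The group $H^1(k,\mu_p)=k^\times/k^{\times p}$ acts transitively on the lifts, by addition to $\varepsilon$. For a lift $\xi$ there is an exact sequence
\begin{equation}\label{twisted}
1\to\mu_p(k)\to\Aut(\xi)\to H^0(k,M)\xrightarrow{\ \delta\ }H^1(k,\mu_p),
\end{equation}
and the stabiliser of $\xi$ in $H^1(k,\mu_p)$ is the image of $\delta$ \cite[I, \S5]{Serre}. Since $\mu_p$ is central, $|\Aut(\xi)|$ depends only on $x$.

\subsection{Integral models}

A class in $H^1(F_v,\Theta)$ is \emph{unramified} if it is inflated from $H^1(F_v^{\rm ur}/F_v,\Theta(F_v^{\rm ur}))$.

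\begin{lem}\label{integral}
Let $v\nmid30$ be a finite prime and let $b\in\cO_v^2$ satisfy $v(\Delta(b))\le1$. The orbit attached to an unramified class in $H^1(F_v,\Theta_b)$ meets $V(\cO_v)$.
\end{lem}

\begin{proof}
Let $R$ be the ring of integers of $F_v^{\rm ur}$. We first show that $\Theta(F_v^{\rm ur})\subset G(R)$.

The Weierstrass model $\mathcal{E}/R$ is the minimal regular model, and its special fibre is integral. Translation by a point of $M(F_v^{\rm ur})$ therefore extends to an automorphism $\tau$ of $\mathcal{E}$. Let $O$ be the zero section. The line bundles $\cO_{\mathcal E}(pO)$ and $\tau^*\cO_{\mathcal E}(pO)$ are isomorphic on the generic fibre. Every vertical divisor is principal, so they are isomorphic on $\mathcal{E}$. Our coordinates form an $R$-basis of $H^0(\mathcal{E},\cO_{\mathcal E}(pO))$, so $\tau$ is induced by a matrix in $\GL_p(R)$. Every unit of $R$ is a $p$-th power and $\mu_p\subset R$. Hence all matrices of determinant one inducing $\tau$ lie in $\SL_p(R)$. This proves the claim for $p=3$.

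For $p=5$, it shows that $g_2$ is integral whenever $(g_1,g_2)\in\Theta(F_v^{\rm ur})$. We have $\Pf(g_1\Phi g_1^t)=\Pf(\Phi)g_1^{-1}$. So $\Pf(w(b))g_1$ is obtained from $\Pf(w(b))$ by the change of variables $g_2$, and has coefficients in $R$. The quadrics \eqref{pfaffians} are linearly independent modulo $v$. Therefore $g_1$ is integral as well.

Finally, $H^1(F_v^{\rm ur}/F_v,G(R))=1$ by Lang's theorem and Hensel's lemma. An unramified cocycle thus has the form $g^{-1}\sigma(g)$ with $g\in G(R)$, and then $g\cdot w(b)\in V(\cO_v)$.
\end{proof}

\section{Iwasawa theory modulo $p$}\label{sec:iwasawa}

\subsection{The cyclotomic deformation}

Fix an isomorphism $\tilde\chi\colon\Gal(F_\infty/F)\to\Z_p$, and let $\chi\in H^1(F,\F_p)$ be its reduction. Put
$$\Omega=\F_p[[T]]\cong\Lambda/p\Lambda,\qquad K=\F_p((T)),\qquad \Psi(\sigma)=(1+T)^{\tilde\chi(\sigma)}.$$
Let $\iota$ be the involution of $\Omega$ which inverts $1+T$. For a finite $\F_p$-linear Galois module $N$, write $\bN=N\otimes\Omega$, with $\sigma$ acting as $\sigma\otimes\Psi(\sigma)$. All cochains are continuous.

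Fix an elliptic curve $E/F$ and put $M=E[p]$. Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those of bad reduction. Let $F_\Sigma$ be the maximal extension of $F$ unramified outside $\Sigma$.

We use the following standard forms of Tate's theorems and Shapiro's lemma; see \cite[Chapters 4, 5 and 8]{Nekovar}. The cohomology groups of $\bN$ over $F_v$ and over $F_\Sigma/F$ are finitely generated $\Omega$-modules. No finite prime $v$ splits completely in $F_\infty$. It follows that $H^0(F_v,\bN)=0$, that $H^2(F_v,\bN)$ is finite, and that
\begin{equation}\label{localrank}
\rank_\Omega H^1(F_v,\bN)=d_v\dim N.
\end{equation}
The sequence $0\to\Omega\to K\to K/\Omega\to0$ gives natural injections with finite cokernel
\begin{equation}\label{shapiro}
\begin{aligned}
H^1(F_\Sigma/F,\bN)\otimes_\Omega K/\Omega&\hookrightarrow H^1(F_\Sigma/F_\infty,N),\\
H^1(F_v,\bN)\otimes_\Omega K/\Omega&\hookrightarrow\bigoplus_{w\mid v}H^1(F_{\infty,w},N).
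\end{aligned}
\end{equation}
The pairing $(m\otimes a,m'\otimes a')\mapsto\beta(m,m')\otimes a\iota(a')$ on $\bM$ induces sesquilinear pairings
$$\langle\ ,\ \rangle_v\colon H^1(F_v,\bM)\times H^1(F_v,\bM)\to\Omega.$$
They are non-degenerate after tensoring with $K$, and their sum over $v$ vanishes on global classes.

\subsection{The local conditions}

Fix a set $P$ of primes above $p$ at which $E$ is not potentially supersingular. For $v\in P$, let $C_v\subset E[p^\infty]$ be the kernel of reduction on a semistable model over an extension of $F_v$. It is Galois-stable and isomorphic to $\Q_p/\Z_p$. By \cite[Proposition 4.3]{CG}, for $w\mid v$ the local Kummer image in $H^1(F_{\infty,w},E[p^\infty])$ equals the image of $H^1(F_{\infty,w},C_v)$. Put $M_v^+=C_v[p]$ for $v\in P$, and $M_v^+=0$ at all other finite primes.

\begin{defn}
For a finite prime $v$, let $\cL_v$ be the set of $z\in H^1(F_v,\bM)$ such that $T^kz$ lies in the image of $H^1(F_v,\bM_v^+)$ for some $k\ge0$. Let $L_v$ be the image of $\cL_v$ in $H^1(F_v,M)$ under reduction modulo $T$.
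\end{defn}

The module $\cL_v$ is \emph{saturated}: if $Tz\in\cL_v$, then $z\in\cL_v$. The group $L_v$ can differ from the Kummer image when $p$ is anomalous or divides a Tamagawa number. This causes no difficulty, because we shall count all orbits, whether locally soluble or not.

\begin{lem}\label{local}
Let $v$ be a finite prime.
\begin{enumerate}[(i)]
\item We have $x\cup x'=0$ for all $x,x'\in L_v$.
\item We have $|L_v|=p^{d_v\dim M_v^+}\,|H^0(F_v,M)|$.
\item If $v\nmid p$, then $\cL_v=H^1(F_v,\bM)$, and every class in $L_v$ is unramified.
\end{enumerate}
\end{lem}

\begin{proof}
The alternating pairing $\beta$ vanishes on $M_v^+$, so $\langle\ ,\ \rangle_v$ vanishes on the image of $H^1(F_v,\bM_v^+)$. Since $\Omega$ is a domain, it vanishes on $\cL_v$. Reducing modulo $T$ gives (i).

By saturation, $L_v\cong\cL_v/T\cL_v$. The rank of $\cL_v$ is $d_v\dim M_v^+$ by \eqref{localrank}, since $H^1(F_v,\bM_v^+)$ injects into $H^1(F_v,\bM)$. Moreover $\cL_v[T]=H^1(F_v,\bM)[T]\cong H^0(F_v,M)$. This gives (ii).

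Let $v\nmid p$, with inertia group $I_v$. Then $H^1(F_v,\bM)$ is torsion by \eqref{localrank}, so it equals $\cL_v$. As $\Psi$ is unramified at $v$, we have $H^1(I_v,\bM)=\bN$ for the finite module $N=H^1(I_v,M)$. Restriction to inertia therefore lands in $H^0(F_v,\bN)=0$. This gives (iii).
\end{proof}

\subsection{Exceptional curves}

For a collection $N=(N_v)_{v\mid p}$ of locally Galois-stable subspaces of $M$, put
\begin{align*}
\cH(N)&=\ker\Big(H^1(F_\Sigma/F,\bM)\to\bigoplus_{v\mid p}H^1(F_v,\bM/\bN_v)\Big),\\
\cS(N)&=\ker\Big(H^1(F_\Sigma/F_\infty,M)\to\bigoplus_{v\mid p}\bigoplus_{w\mid v}H^1(F_{\infty,w},M/N_v)\Big).
\end{align*}
By \eqref{shapiro} we have $\corank_\Omega\cS(N)=\rank_\Omega\cH(N)$.

\begin{defn}
The curve $E$ is \emph{$P$-exceptional} if $\cH(M^+)$ has positive rank for some $\Sigma$.
\end{defn}

\begin{prop}\label{criterion}
Suppose that $E$ is not $P$-exceptional, and let $F'/F$ be a finite Galois $p$-extension, possibly trivial.
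\begin{enumerate}[(a)]
\item If $P$ consists of all primes above $p$ at which $E$ is not potentially supersingular, then $E/F'$ satisfies $(\mathrm{M}_p)$.
\item If $P=\emptyset$, then $E/F'$ satisfies $(\mathrm{A}_p)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first reduce to $F'=F$, as in \cite{HM}. Choose $\Sigma$ so that $F'\subset F_\Sigma$. The group $\cS(M^+)$ is finite. Let $\cS'$ be the corresponding group over $F'_\infty$, and put $Q=\Gal(F'_\infty/F_\infty)$. By inflation and restriction, the map
$$H^1(F_\Sigma/F_\infty,M)\to H^1(F_\Sigma/F'_\infty,M)^Q$$
has finite cokernel. The finitely many local restriction maps above $p$ have finite kernels. Hence $(\cS')^Q$ is finite. The augmentation ideal of $\F_p[Q]$ is nilpotent, so $\cS'$ is finite. We may therefore replace $F$ by $F'$ and assume that $\cH(M^+)$ has rank zero.

In case (a), put $D_v=C_v$ for $v\in P$ and $D_v=E[p^\infty]$ for the other $v\mid p$. In case (b), put $D_v=0$. Let $N_v=D_v[p]$, and let $Z$ be the Selmer group over $F_\infty$ in case (a) and the fine Selmer group in case (b). Then $Z\subset H^1(F_\Sigma/F_\infty,E[p^\infty])$, and $Z$ maps to zero in each $H^1(F_{\infty,w},E[p^\infty]/D_v)$.

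Every element of $Z[p]$ comes from $H^1(F_\Sigma/F_\infty,M)$. Since $D_v$ is divisible, the maps
$$H^1(F_{\infty,w},M/N_v)\to H^1(F_{\infty,w},E[p^\infty]/D_v)$$
have finite kernels. So a subgroup of finite index in the preimage of $Z[p]$ lies in $\cS(N)$, and
\begin{equation}\label{corank}
\corank_\Omega Z[p]\le\rank_\Omega\cH(N).
\end{equation}

In case (b) we have $N=M^+$. Thus $\fY/p\fY$ is finite, and $(\mathrm{A}_p)$ follows from Nakayama's lemma.

In case (a), put $s=s(E/F)$ and consider the localisation map
$$\cH(N)\otimes K\to\bigoplus_{v\mid p,\ v\notin P}H^1(F_v,\bM)\otimes K.$$
Its kernel is $\cH(M^+)\otimes K=0$. Its target has dimension $2s$ and carries a non-degenerate pairing. At every finite prime not occurring in the sum, the classes of $\cH(N)$ lie in $\cL_v$, where $\langle\ ,\ \rangle_v$ vanishes. By global reciprocity the image is totally isotropic, and so $\rank_\Omega\cH(N)\le s$. Now \eqref{lower} and \eqref{corank} give
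$$s+\rank_\Omega\fX[p]\le\rank_\Lambda\fX+\rank_\Omega\fX[p]=\rank_\Omega\fX/p\fX\le s.$$
Hence $\fX$ has rank $s$ and $\fX[p]$ is finite. This is $(\mathrm{M}_p)$.
\end{proof}

\section{The reciprocity law}\label{sec:reciprocity}

\subsection{The local invariants}

Let $W_v\subset H^1(F_v,\Theta)$ be the set of classes whose image in $H^1(F_v,M)$ lies in $L_v$. Represent $\xi\in W_v$ by a cocycle $(\varepsilon,x)$. Choose a cocycle $z$ with values in $\bM$ whose class lies in $\cL_v$ and reduces to that of $x$. After changing $z$ by a coboundary, we may write
$$z\equiv x+Ty\pmod{T^2}$$
for a cochain $y$ with values in $M$. Since $\Psi\equiv1+\chi T\pmod{T^2}$, the cocycle condition on $z$ gives $dy=-\chi\cup x$. By \eqref{cocycle}, the cochain
\begin{equation}\label{massey}
c=y\cup x+\chi\cup\varepsilon
\end{equation}
satisfies $dc=-\chi\cup x\cup x+\chi\cup x\cup x=0$. So it defines a class in $H^2(F_v,\mu_p)$.

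\begin{defn}
The \emph{local invariant} of $\xi\in W_v$ is $\lambda_v(\xi)=\inv_v(c)\in\F_p$.
\end{defn}

\begin{lem}\label{lambda}
The function $\lambda_v$ is well defined, and it has the following properties.
\begin{enumerate}[(i)]
\item For $a\in H^1(F_v,\mu_p)$, we have $\lambda_v(a\cdot\xi)=\lambda_v(\xi)+\inv_v(\chi\cup a)$.
\item If $v\nmid p$ and $\xi$ is unramified, then $\lambda_v(\xi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
First fix $(\varepsilon,x)$. Two choices of $z$ differ by $Tu$ for a cocycle $u$, and the class of $u$ lies in $\cL_v$ by saturation. The corresponding cocycles $c$ differ by $\bar u\cup x$, where $\bar u$ is the reduction of $u$. This is a coboundary by Lemma \ref{local}(i).

Next replace $(\varepsilon,x)$ by the cocycle $\sigma\mapsto\theta^{-1}(\varepsilon_\sigma,x_\sigma)\sigma(\theta)$, where $\theta=(a,m)$. By Lemma \ref{heis}, its components are
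$$\varepsilon'=\varepsilon+da-m\cup x+x\cup m-m\cup dm,\qquad x'=x+dm.$$
Adding to $z$ the coboundary of $m\otimes1\in\bM$ gives $y'=y+\chi\cup m$. Substituting in \eqref{massey}, we find
$$c'-c=y\cup dm+\chi\cup x\cup m+\chi\cup da=-d(y\cup m+\chi\cup a).$$
Hence $\lambda_v$ is well defined, and (i) is immediate from \eqref{massey}.

For (ii), take $(\varepsilon,x)$ to be inflated from $\Gal(F_v^{\rm ur}/F_v)\cong\hat\Z$. We may take $z$ to be the unramified cocycle whose value at Frobenius is $x_{\rm Frob}\otimes1$. Then $c$ is inflated from $\hat\Z$, and $H^2(\hat\Z,\mu_p)=0$.
\end{proof}

Note that $W_v$ and $\lambda_v$ depend on $E$ only through the local Galois module $M$, its pairing $\beta$, and the subspace $M_v^+$.

\subsection{The classes attached to an exceptional curve}

Let $S$ be a finite set of places and let $S_f$ be its set of finite places. We call $S$ \emph{large} if it contains the places above $30\infty$, the ring $\cO_S$ is a principal ideal domain, and $\chi$ is non-zero on the decomposition group of some prime in $S_f$. Every finite set of places is contained in a large one.

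\begin{defn}
A class $\xi\in H^1(F,\Theta)$ is \emph{$S$-null} if its image in $H^1(F,M)$ is non-zero, it is unramified outside $S$, it satisfies $\xi_v\in W_v$ for all $v\in S_f$, and
\begin{equation}\label{null}
\sum_{v\in S_f}\lambda_v(\xi_v)=0.
\end{equation}
\end{defn}

In the next proposition, $S$ need not contain the primes of bad reduction. This will allow us to keep $S$ fixed while the curve varies.

\begin{prop}\label{many}
Let $S$ be large. If $E$ is $P$-exceptional and $E(F)[p]=0$, then the number of $S$-null classes is at least
$$(p-1)\,p^{|S|-1}\,|\mu_p(F)|.$$
\end{prop}

\begin{proof}
As $H^0(F,M)=0$, the module $H^1(F_\Sigma/F,\bM)$ is free over $\Omega$. Divide a non-zero element of $\cH(M^+)$ by the largest possible power of $T$. We obtain a class $z$ with non-zero reduction $x\in H^1(F,M)$ and with $z_v\in\cL_v$ for every finite $v$.

By Lemma \ref{local}(i), the class $x\cup x\in H^2(F,\mu_p)$ vanishes at every finite place. It vanishes at the infinite places because $p$ is odd. Hence it is zero, and $x$ lifts to $H^1(F,\Theta)$.

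Fix a cocycle $z\equiv x+Ty\pmod{T^2}$ representing our class. Every lift $\xi$ of $x$ is represented by a cocycle of the form $(\varepsilon,x)$. Then \eqref{massey} is a global $2$-cocycle with values in $\mu_p$, and its invariant at a finite place $v$ is $\lambda_v(\xi_v)$. The reciprocity law for the Brauer group gives
$$\sum_{v\nmid\infty}\lambda_v(\xi_v)=0.$$
By Lemma \ref{lambda}(ii), every lift of $x$ which is unramified outside $S$ is therefore $S$-null.

We now count such lifts. For $v\notin S$, the class $x_v$ is unramified by Lemma \ref{local}(iii). It has an unramified lift, because $\Theta(F_v^{\rm ur})\to M(F_v^{\rm ur})$ is onto and a cocycle on $\hat\Z$ may be given any value at Frobenius. So for any global lift $\xi$ there are $a_v\in F_v^\times$, almost all equal to $1$, such that $a_v\cdot\xi_v$ is unramified for all $v\notin S$. Since $\cO_S$ is principal, some $a\in F^\times$ has $v(a)=v(a_v)$ for all $v\notin S$. Local units outside $S$ define unramified classes in $H^1(F_v,\mu_p)$. Hence $ua\cdot\xi$ is unramified outside $S$ for every $u\in\cO_S^\times$.

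By \eqref{twisted} and $H^0(F,M)=0$, the group $F^\times/F^{\times p}$ acts freely on the lifts of $x$. We thus obtain
$$|\cO_S^\times/\cO_S^{\times p}|=p^{|S|-1}|\mu_p(F)|$$
distinct $S$-null classes above $x$. The same argument applies to $tz$ for each $t\in\F_p^\times$.
\end{proof}

\section{Counting orbits with local conditions}\label{sec:count}

Normalise additive Haar measures by $\Vol(\cO_v)=1$ for finite $v$ and $\Vol(F_{\mathbb R}/\cO)=1$, where $F_{\mathbb R}=F\otimes\mathbb{R}$. A generator $\omega$ of the invariant top forms on $G$ over $\Z$ then gives measures on $G(F_v)$ and $G(F_{\mathbb R})$. The group $G$ has strong approximation and Tamagawa number one \cite{Weil}, so that
\begin{equation}\label{tamagawa}
\Vol\big(G(\cO)\backslash G(F_{\mathbb R})\big)\prod_{v\nmid\infty}\Vol(G(\cO_v))=1.
\end{equation}
Put $\kappa_S=\prod_{v\notin S}\Vol(G(\cO_v))^{-1}$. Since $\Vol(G(\cO_v))=1+O(Nv^{-2})$, we have $\kappa_S\to1$ as $S$ exhausts the places of $F$.

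\subsection{The geometry of numbers}

We use the fundamental domain of \cite[\S2.2]{BSW}. Apart from a negligible set, the curves of height less than $X$ are in bijection with the pairs $b$ in a finite disjoint union
\begin{equation}\label{domain}
\bigsqcup_i\ \big\{b\in\cO^2\cap R(c_iX):\ b\in\cB_v^{(i)}\text{ for all finite }v\big\}.
\end{equation}
Here $i$ runs over the ideal classes of $F$, and the $c_i$ are positive constants. The set $\cB_v^{(i)}\subset\cO_v^2$ is a weighted rescaling of the set of minimal pairs $\{b\in\cO_v^2: v(A)<4\text{ or }v(B)<6\}$, and is equal to that set for almost all $v$. The region $R(X)\subset F_{\mathbb R}^2$ is the dilate by $(X^{4/d},X^{6/d})$ of a bounded region whose boundary has measure zero. In particular, $\Vol(R(X))$ is a positive multiple of $X^{10}$.

Call $\Phi\in V(F)$ \emph{generic} if $b=\pi(\Phi)$ satisfies $\Delta(b)\neq0$ and $E_b(F)[p]=0$, and the class of $\Phi$ in $H^1(F,E_b[p])$ is non-zero.

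\begin{thm}[Bhargava--Shankar \cite{BS3,BS5}, Bhargava--Shankar--Wang {\cite[\S\S3--5]{BSW}}]\label{count}
Let $\cV\subset V(\A_f)$ be compact, open and stable under $\prod_vG(\cO_v)$. The number of $G(\cO)$-orbits of generic $\Phi\in V(F)\cap\cV$ with $\pi(\Phi)\in R(X)$ is at most
$$\Vol(\cV)\cdot\Vol\big(G(\cO)\backslash\pi^{-1}(R(X))\big)+o(X^{10}).$$
\end{thm}

\begin{rem}
This is the lattice point count with finitely many congruence conditions on which the Selmer averages in those papers rest: the generic points in the cusp are negligible, and the main body is counted by its volume. We do not use their sieve to locally soluble orbits.

The sources work with $\bar G=G/\mu_p$, and the translation is as follows. After rescaling, $V(F)\cap\cV$ is a union of congruence classes in $V(\cO)$. The image $\Gamma$ of $G(\cO)$ has finite index in $\bar G(\cO)$, and generic points have trivial stabiliser in $\bar G(F)$. Our count is therefore the count of $\bar G(\cO)$-orbits with the invariant congruence weight $\Phi\mapsto\sum_{\gamma\in\Gamma\backslash\bar G(\cO)}1_{\cV}(\gamma\Phi)$.
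\end{rem}

We also need the change of measure formula of \cite{BS3,BS5}. There is a constant $\mathcal{J}\in\Q^\times$ such that the map $(g,b)\mapsto g\cdot w(b)$ pulls the standard volume form on $V$ back to
\begin{equation}\label{jacobian}
\mathcal{J}\,\omega\wedge dA\wedge dB.
\end{equation}
By $G$-invariance, the same holds over any completion with $w$ replaced by any local analytic section of $\pi$ over $\{\Delta\ne0\}$.

\subsection{Local constancy}

\begin{lem}\label{constant}
Let $v$ be finite and let $b_0\in F_v^2$ satisfy $\Delta(b_0)\ne0$. If $v\in P$, assume that $v(j(E_{b_0}))\le0$. There is a compact open neighbourhood $U$ of $b_0$ with the following properties.
\begin{enumerate}[(i)]
\item For $b\in U$, the local data $(M,\beta,M_v^+)$ of $E_b$ can be identified with those of $E_{b_0}$. This identifies $H^1(F_v,\Theta_b)$, $W_v$ and $\lambda_v$ for all $b\in U$.
\item For each $\xi\in H^1(F_v,\Theta_{b_0})$ there is an analytic section $\Phi_\xi\colon U\to V(F_v)$ of $\pi$ whose values have class $\xi$. The order of the stabiliser of $\Phi_\xi(b)$ in $G(\cO_v)$ is independent of $b$.
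\end{enumerate}
\end{lem}

\begin{proof}
By the inverse function theorem, applied over a splitting field, the geometric points of a finite \'etale cover extend near $b_0$ to disjoint continuous sections, compatibly with the Galois action. Apply this to the finite \'etale group scheme $b\mapsto\Theta_b$. It identifies the pairs $(M,\beta)$ and the groups $\Theta_b$.

If $v\in P$, choose a change of variables over a finite extension of $F_v$ which takes $E_{b_0}$ to a semistable integral equation. The same change of variables works for all nearby $b$. A non-zero point of $M$ lies in $M_v^+$ exactly when its new $x$-coordinate is not integral. This condition is open and closed, which proves (i).

The set $H^1(F_v,\Theta_{b_0})$ is finite. For each class $\xi$, choose a point of its orbit. The map $\pi$ is smooth there, so it has a local analytic section $\Phi_\xi$ through that point. The sets $\{g:g\cdot w(b)=\Phi_\xi(b)\}$ and the stabilisers of $\Phi_\xi(b)$ are pulled back from finite \'etale covers of $\{\Delta\circ\pi\ne0\}\subset V$. Their points therefore also vary continuously and Galois-equivariantly. Since $G(\cO_v)$ is open and closed in $G(F_v)$, we obtain (ii) after shrinking $U$.
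\end{proof}

We call a non-empty compact open subset of such a neighbourhood a \emph{cell}.

\subsection{Classes with prescribed localisations}

Fix a large set $S$ and a cell $U_v$ for each $v\in S_f$. Let $\mathcal{U}(X)$ be the set of $b\in F^2\cap R(X)$ such that
\begin{enumerate}
\item $b\in U_v$ for $v\in S_f$;
\item $b\in\cO_v^2$ and $v(\Delta(b))\le1$ for $v\notin S$; and
\item $E_b(F)[p]=0$.
\end{enumerate}

\begin{prop}\label{prescribed}
Fix a local class $\xi_v$ over the cell $U_v$ for each $v\in S_f$. Consider the pairs $(b,\xi)$ with $b\in\mathcal{U}(X)$ and $\xi\in H^1(F,\Theta_b)$ such that $\xi$ is unramified outside $S$, localises to $\xi_v$ for $v\in S_f$, and has non-zero image in $H^1(F,E_b[p])$. Their number is at most
$$\kappa_S\,\frac{|\mu_p(F)|}{p^{r_1+3r_2}}\prod_{v\in S_f}\frac{\Vol(U_v)}{|\Aut(\xi_v)|}\cdot\Vol(R(X))+o(X^{10}).$$
\end{prop}

\begin{proof}
For $v\in S_f$, put $\cV_v=G(\cO_v)\cdot\Phi_{\xi_v}(U_v)$, and let $e_v$ be the order of the stabiliser in Lemma \ref{constant}(ii). The map $G(\cO_v)\times U_v\to\cV_v$ is a local isomorphism with fibres of size $e_v$. So $\cV_v$ is compact and open, and \eqref{jacobian} gives
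$$\Vol(\cV_v)=\frac{|\mathcal{J}|_v\Vol(G(\cO_v))\Vol(U_v)}{e_v}.$$
For $v\notin S$ put $\cV_v=V(\cO_v)$, which has volume one. Let $\cV=\prod_v\cV_v$.

At an infinite place, $H^1(F_v,\Theta_b)$ is trivial because $\Theta_b$ has odd order. The group $\Theta_b(F_v)$ has order $p$ if $v$ is real and $p^3$ if $v$ is complex. The group $G(\cO)$ acts on $V(F_{\mathbb R})$ with kernel $\mu_p(F)$, and the quotient acts freely almost everywhere. Hence
$$\Vol\big(G(\cO)\backslash\pi^{-1}(R(X))\big)=\frac{|\mu_p(F)|}{p^{r_1+3r_2}}\prod_{v\mid\infty}|\mathcal{J}|_v\cdot\Vol\big(G(\cO)\backslash G(F_{\mathbb R})\big)\Vol(R(X)).$$
For $v\notin S$, the polynomial map $(g,b)\mapsto g\cdot w(b)$ has integral coefficients. The factor $|\mathcal J|_v$ is $1$ for all but finitely many $v$, and from now on we include those finitely many primes in every large set. Then $\prod_{v\in S}|\mathcal J|_v=1$. By \eqref{tamagawa} and Theorem \ref{count}, the number of generic $G(\cO)$-orbits in $V(F)\cap\cV$ above $R(X)$ is at most
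\begin{equation}\label{orbits}
\kappa_S\,\frac{|\mu_p(F)|}{p^{r_1+3r_2}}\prod_{v\in S_f}\frac{\Vol(U_v)}{e_v}\cdot\Vol(R(X))+o(X^{10}).
\end{equation}

Now let $(b,\xi)$ be one of our pairs and let $\Phi\in V(F)$ lie in its orbit. Then $\Phi$ is generic. By \eqref{twisted}, its stabiliser in $G(F)$ is the central subgroup $\mu_p(F)\subset G(\cO)$. So the $G(\cO)$-orbits in $G(F)\Phi\cap\cV$ are in bijection with $G(\cO)\backslash\{g\in G(F):g\Phi\in\cV\}$. By strong approximation, their number is $\prod_{v\nmid\infty}n_v$, where
$$n_v=\#\,G(\cO_v)\backslash\{g\in G(F_v):g\Phi\in\cV_v\}.$$
For $v\notin S$ we have $n_v\ge1$ by Lemma \ref{integral}. For $v\in S_f$, the fibre of $\cV_v$ above $b$ is the single orbit $G(\cO_v)\Phi_{\xi_v}(b)$, so $n_v=|\Aut(\xi_v)|/e_v$.

Distinct pairs give distinct $G(F)$-orbits. The result follows on dividing \eqref{orbits} by $\prod_{v\in S_f}n_v$.
\end{proof}

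\section{The local mass}\label{sec:mass}

We now sum the bound of Proposition \ref{prescribed} over the local classes allowed by the reciprocity law.

\begin{lem}[Total local mass]\label{mass}
For every finite prime $v$,
$$\sum_{\xi\in W_v}\frac{1}{|\Aut(\xi)|}=p^{1+d_v+d_v\dim M_v^+}.$$
\end{lem}

\begin{proof}
Every $x\in L_v$ lifts, by Lemma \ref{local}(i). By \eqref{twisted} it has $|H^1(F_v,\mu_p)|/|\operatorname{im}\delta|$ lifts, and each of them has $|\mu_p(F_v)|\,|\ker\delta|$ automorphisms. The lifts of $x$ therefore have total mass
$$\frac{|F_v^\times/F_v^{\times p}|}{|\mu_p(F_v)|\,|H^0(F_v,M)|}=\frac{p^{1+d_v}}{|H^0(F_v,M)|}.$$
Multiply this by the value of $|L_v|$ in Lemma \ref{local}(ii).
\end{proof}

Put $d_P=\sum_{v\in P}d_v$.

\begin{lem}[Null mass]\label{nullmass}
Let $S$ be large. The sum of $\prod_{v\in S_f}|\Aut(\xi_v)|^{-1}$ over the tuples $(\xi_v)\in\prod_{v\in S_f}W_v$ which satisfy \eqref{null} is $p^{|S_f|+d+d_P-1}$.
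\end{lem}

\begin{proof}
By Lemma \ref{mass}, the sum over all tuples is $p^{|S_f|+d+d_P}$. Choose $v\in S_f$ at which $\chi$ is non-zero. By local duality there is an $a\in H^1(F_v,\mu_p)$ with $\inv_v(\chi\cup a)=1$. The action of $a$ permutes $W_v$ and preserves $|\Aut|$. By Lemma \ref{lambda}(i), it increases $\lambda_v$ by $1$. Hence the $p$ values of $\sum_v\lambda_v$ carry equal mass.
\end{proof}

\begin{cor}\label{cell}
The number of $b\in\mathcal{U}(X)$ for which $E_b$ is $P$-exceptional is at most
$$\frac{\kappa_S}{(p-1)p^{d-d_P}}\prod_{v\in S_f}\Vol(U_v)\cdot\Vol(R(X))+o(X^{10}).$$
\end{cor}

\begin{proof}
Since $|S|=|S_f|+r_1+r_2$ and $d=r_1+2r_2$, we have
$$(|S_f|+d+d_P-1)-(r_1+3r_2)=|S|-1+d_P-d.$$
By Proposition \ref{prescribed} and Lemmas \ref{constant}(i) and \ref{nullmass}, the number of $S$-null classes, summed over $b\in\mathcal{U}(X)$, is at most
$$\kappa_S\,|\mu_p(F)|\,p^{|S|-1+d_P-d}\prod_{v\in S_f}\Vol(U_v)\cdot\Vol(R(X))+o(X^{10}).$$
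By Proposition \ref{many}, each exceptional $b$ accounts for at least $(p-1)p^{|S|-1}|\mu_p(F)|$ of them.
\end{proof}

\section{Statistical consequences}\label{sec:stats}

\subsection{The tail estimate}

It remains to cover most of a congruence family by sets of the form $\mathcal{U}(X)$. We only need a tail estimate for the curves themselves, and this is elementary.

\begin{lem}\label{tail}
For large $Y$, the number of $b\in\cO^2\cap R(X)$ such that $v(\Delta(b))\ge2$ for some prime with $Nv>Y$ is
$$O\Big(\frac{X^{10}}{Y}+\frac{X^{10}}{\log X}\Big).$$
\end{lem}

\begin{proof}
A ball of radius $r$ in $F_{\mathbb R}$ contains $O(r^d/N\mathfrak{a}+1)$ elements of any coset of a non-zero ideal $\mathfrak{a}$. We may discard the $O(X^6)$ pairs with $A\Delta(b)=0$, and we may assume that $v\nmid6$.

If $v\mid A$, then $v\mid B$ and $Nv\ll X^4$. There are $O(X^{10}/Nv^2)$ such pairs. If $v\nmid A$, then for each $A$ the coefficient $B$ lies in at most two classes modulo $v^2$. There are $O(X^4(X^6/Nv^2+1))$ such pairs. Moreover $Nv\ll X^6$, because $\Delta(b)$ has norm $O(X^{12})$. There are $O(X^6/\log X)$ primes in this range, and summing over $v$ gives the lemma.
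\end{proof}

\subsection{The density of exceptional curves}

\begin{thm}\label{density}
Let $\fF$ be a congruence family, and let $P$ be a set of primes above $p$ at which no curve of $\fF$ is potentially supersingular. The $P$-exceptional curves have upper density in $\fF$ at most
$$\boxed{\frac{1}{(p-1)p^{d-d_P}}}\quad.$$
\end{thm}

\begin{proof}
It suffices to treat one piece of \eqref{domain}. Let $\cB_v$ be the set of $b\in\cB_v^{(i)}$ with $\Delta(b)\neq0$ which satisfy the condition defining $\fF$ at $v$, if there is one. For $v\in P$ we also impose $v(j(E_b))\le0$, which does not change the family. Each $\cB_v$ is open and non-empty, and its boundary has measure zero. For almost all $v$, it has volume $1-Nv^{-10}$ and contains all integral pairs with $v(\Delta)\le1$. By Lemma \ref{tail}, the number of $b\in R(X)$ in this piece of the family is
$$(\nu+o(1))\Vol(R(X)),\qquad\nu=\prod_v\Vol(\cB_v)>0.$$

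Fix $\eta>0$ and $Y$, and choose a large set $S$ containing all primes of norm at most $Y$. For each $v\in S_f$, choose finitely many disjoint cells in $\cB_v$ which cover all of it except a set of volume at most $\eta/|S_f|$. Every $b$ in our piece then lies in one of finitely many sets $\mathcal{U}(X)$, with three exceptions:
\begin{enumerate}
\item those outside the chosen cells, of which there are $O(\eta X^{10})+o(X^{10})$;
\item those with $v(\Delta(b))\ge2$ for some $v\notin S$, of which there are $O(X^{10}/Y)+o(X^{10})$;
\item those with $E_b(F)[p]\ne0$, of which there are $o(X^{10})$, by Hilbert's irreducibility theorem applied to the $p$-division polynomial.
\end{enumerate}
The constants in the $O$-terms do not depend on $S$. Summing Corollary \ref{cell} over the products of cells, we find that the upper density of exceptional curves is at most
$$\frac{1}{(p-1)p^{d-d_P}}\cdot\frac{\kappa_S\prod_{v\in S_f}\Vol(\cB_v)}{\nu}+O\Big(\eta+\frac1Y\Big).$$
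The second factor of the main term tends to $1$ as $Y\to\infty$. Let $\eta\to0$ and $Y\to\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
For (b), apply Theorem \ref{density} with $P=\emptyset$ and use Proposition \ref{criterion}(b).

For (a), note that the condition $v(j(E_b))>0$ is open and closed. So $\fF$ is a finite disjoint union of congruence families, on each of which the set $P$ of primes above $p$ that are not potentially supersingular is constant. On such a family $d-d_P=s(E/F)\ge s$. Apply Theorem \ref{density} and Proposition \ref{criterion}(a) to each of them.
\end{proof}

Theorem \ref{fine} is part (b) for the family of all curves. Corollaries \ref{allcurves} and \ref{overQ} are part (a) with $s=0$.

\begin{proof}[Proof of Theorem \ref{ordinary}]
Here $s(E/F)=0$. By Theorem \ref{main}(a), the module $\fX(E/F)$ is torsion with $\mu=0$ for at least $75\%$ of the curves. Fix such a curve. Its Mordell--Weil ranks over the layers $F_n$ of $F_\infty$ are bounded by the $\Z_5$-rank of $\fX(E/F)$, so they are constant from some $n$ onwards.

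The torsion subgroup of $E(F_\infty)$ is finite \cite{Ribet}, say of order $m$. Every $Q\in E(F_\infty)$ has a non-zero multiple in $E(F_n)$. Hence $\sigma Q-Q$ is torsion for every $\sigma\in\Gal(F_\infty/F_n)$, and so $mQ\in E(F_n)$. Therefore $E(F_\infty)$ is finitely generated.
\end{proof}

\end{document}
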